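\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,algorithm,algpseudocode}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\Ren}{\mathcal R}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\sH}{\mathsf H}
\newcommand{\sW}{\mathsf W}
\newcommand{\sn}{\mathsf n}
\newcommand{\Step}{\mathsf{Step}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\deq}{\coloneqq}
\newcommand{\mmid}{\,\|\,}
\renewcommand{\d}{\mathrm d}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\supp}{supp}

\title{Complexity of Log-Concave Sampling in R\'enyi-Infinity Divergence}
\author{Claude}
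\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the query complexity of sampling from a well-conditioned log-concave distribution on $\R^d$ with a bounded density ratio. The complexity is $d^{1/4}$ when queries return the potential and its gradient, and $d^{1/2}$ when they return only the gradient. The lower bounds concern the expected cost of arbitrary randomized algorithms, and they apply in particular to exact samplers. To our knowledge they are the first lower bounds for log-concave sampling that are polynomial in the dimension at constant condition number and constant accuracy. In total variation, by contrast, $d^{o(1)}$ queries are known to suffice. The hard instance hides a small step in the potential behind a multiscale Gaussian field. The matching algorithm runs a bouncy particle dynamics and certifies its trajectory by randomized tests.
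\end{abstract}

\section{Introduction}

\subsection{Motivation and background}

Does sampling from a well-conditioned log-concave distribution $\pi\propto\exp(-f)$ on $\R^d$ take polynomially many queries in $d$? For a long time, all algorithms had polynomial dimension dependence, while the best lower bound was $\Omega(\log d)$~\cite{CDLLN24}. Chewi and Wibisono~\cite{CW26} showed that the same dimension dependence governs non-log-concave sampling in Fisher information. They proposed this connection as a route to a polynomial lower bound for high-accuracy log-concave sampling.

Since then the upper bounds have fallen quickly. The exponent for high-accuracy sampling went from $1/2$ to $1/3$~\cite{CCRZ26}, to $1/4$~\cite{CCLZ26a,CCLZ26b}, and to $1/5$~\cite{CCLZ26c}. At constant accuracy in total variation the exponent is zero~\cite{Ope26}, and it remains zero at any inverse polynomial accuracy~\cite{GYH26}. The best lower bound at constant accuracy is now $\exp(\Omega(\log^{1/3}d))$~\cite{ZS26b}. One might conclude that polynomial dimension dependence is never intrinsic.

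These guarantees, however, allow the output law $\mu$ to exceed $\pi$ by a large factor on rare events. Several standard requirements do not allow this. An \emph{$M$-warm start} is a law with $\mu\le M\pi$, or equivalently
\[
 \Ren_\infty(\mu\mmid\pi)\deq\log\operatorname*{ess\,sup}\frac{\d\mu}{\d\pi}\le\log M\,.
\]
This is the classical hypothesis of mixing time bounds~\cite{LV07,WSC22}. Pure differential privacy calls for pointwise bounds on the density ratio~\cite{MV22}. Exact sampling, which the ideal proximal sampler assumes at each iteration, calls for $\mu=\pi$. We therefore ask:
\begin{center}
\emph{How many queries does it take to sample from a law $\mu$ with $\Ren_\infty(\mu\mmid\pi)\le1$?}
\end{center}

\subsection{Contributions}

We answer this question up to logarithmic factors for potentials with $I\preceq\nabla^2f\preceq3I$ and a known minimizer.
\begin{center}
\begin{tabular}{lcc}
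oracle & lower bound (Theorem~\ref{thm:lower}) & upper bound (Theorem~\ref{thm:upper})\\\hline
values and gradients & $d^{1/4}/\log^{7/4}d$ & $d^{1/4}\log^{O(1)}d$\\
gradients only & $d^{1/2}$ & $d^{1/2}\log^{O(1)}d$
\end{tabular}
\end{center}
Both lower bounds continue to hold when queries also return the Hessian. The results have the following consequences.
\begin{enumerate}
\item Exact sampling needs polynomially many queries, even in expectation.
\item Producing a warm start is polynomially harder than sampling in total variation. Even an $\exp(d^{0.99})$-warm start costs $d^{\Omega(1)}$ queries.
\item Function values give a quadratic speedup over gradients alone.
\end{enumerate}
We also obtain lower bounds for small total variation error, for R\'enyi divergences of large order, and for the $L^\infty$ analogue of the relative Fisher information (Corollary~\ref{cor:lower}).

Two limitations should be stated. We do not prove a polynomial lower bound in the form posed in~\cite{CW26}, where the R\'enyi order is fixed and factors of $\log(1/\eps)$ are free. Also, our algorithm is not exact, so for exact sampling we prove only the lower bounds.

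\subsection{An analogy with numerical integration}

Suppose that a sampler is about to output $X$. To give $X$ the correct weight, it must account for the difference in potential between $X$ and the bulk of $\pi$, which lies at distance about $\sqrt d$. With gradients alone, this amounts to integrating $\nabla f$ along a path of that length. A smooth step of unit height fits in a slab of unit width, so fewer than $\sqrt d$ queries will miss it.

Function values reveal the step, unless the rest of the potential is rough. With $T$ queries, the path has gaps of length $\rho=\sqrt d/T$. A random potential with bounded Hessian can change unpredictably by $\rho^2/\sqrt d$ across such a gap. This conceals a unit step when $\rho^2\gg\sqrt d$, that is, when $T\ll d^{1/4}$.

\subsection{Additional related work}

Hidden bumps were used for Fisher information lower bounds in~\cite{CGLL23}. Nearly tight bounds for Gaussian targets under a fixed query budget appear in~\cite{ZS26a}. Gaussians cannot give our bounds, since one Hessian query determines them. Algorithms with $\Ren_\infty$ guarantees are known for polytopes and convex bodies~\cite{MV22,KZ25}, and exact sampling in fixed dimension is studied in~\cite{OW26}.

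The chain underlying our algorithm, including its half-turns with bounces, is a variant of the proximal bouncy particle sampler of Chen, Chewi, Lu and Zhang~\cite{CCLZ26a}; see also~\cite{BVD18,YGC26}. Their $d^{1/4}$ bound is in total variation and assumes a R\'enyi warm start. What we add is the pair of tests that yields pointwise domination, and the recursion around them. The idea of absorbing the error of a gradient estimate into Gaussian noise appears in~\cite{CCLZ26b,CCLZ26c,Ope26}. We also use the path reversal identity of Crooks~\cite{Cro98}, the forward--backward martingales of Lyons and Zheng~\cite{LZ88}, the Gaussian case of Wang's Harnack inequality~\cite{Wan97}, and a martingale coupling in the style of~\cite{EMZ20}.

\section{Setting and a review of the proximal sampler}\label{sec:review}

Notation and standard facts are collected in Appendix~\ref{app:notation}. As in~\cite[Assumption 1]{CW26}, we consider the class
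\[
 \F\deq\{f\in C^2(\R^d):\ I\preceq\nabla^2f\preceq3I,\ \nabla f(0)=0\}\,,\qquad \pi_f\propto\exp(-f)\,.
\]
Algorithms are measurable, randomized and adaptive. We write $\mu_f$ for the output law on input $f$. The \emph{cost} of an algorithm is the supremum over $f\in\F$ of its expected number of queries.

The proximal sampler~\cite{LST21,CCSW22} with step size $\tau$ draws $y\sim\N(x,\tau I)$, and then draws a new point from the density proportional to $\exp(-f(\cdot)-|\cdot-y|^2/(2\tau))$. For a small constant $\tau$, an affine change of variables puts this density in the \emph{near-Gaussian} form
\begin{equation}\label{eq:near}
 \nu_F\propto\exp\bigl(-\tfrac12|x|^2-F(x)\bigr)\,,\qquad \|\nabla^2F\|\le h\,,\quad|\nabla F(0)|\le h\,,\quad h\le h_0\,.
\end{equation}
Here $h_0$ is a small universal constant.

\subsection{The reflected chain}

Let $\gamma\deq\N(0,I_d)$ and $\Pi\deq\nu_F\otimes\gamma$. Fix a small $r>0$ and let $\bar r\deq\sqrt{1-r^2}$. For a state $s=(x,v)$ define
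\[
 y\deq\bar rx+rv\,,\qquad w\deq rx-\bar rv\,,\qquad b\deq r\nabla F(\bar ry)\,,\qquad z\deq w+b\,.
\]
Under $\Pi$, the law of $z$ given $y$ is proportional to $e^{-\psi}\gamma$, where $\psi(z)\deq F(\bar ry+r(z-b))-\langle b,z\rangle$. We have
\begin{equation}\label{eq:psi}
 \|\nabla^2\psi\|\le hr^2\,,\qquad|\nabla\psi(z)|\le hr^2|z-b|\,,\qquad|b|\le hr(1+|y|)\,.
\end{equation}

One \emph{step} of the chain has three parts.
\begin{enumerate}
\item Perform a \emph{turn} $z\mapsto z'=-z+E$, where $E$ is specified below.
\item Set $w'=z'-b$ and $(x',v')=(\bar ry+rw',\,ry-\bar rw')$.
\item Replace $v'$ by $-(1-r)v'+\sigma\xi$, where $\xi\sim\gamma$ and $\sigma^2=1-(1-r)^2$.
\end{enumerate}
If the turn preserves $e^{-\psi}\gamma$, then the step preserves $\Pi$. In formulas, the new state is
\begin{equation}\label{eq:step}
 \mathsf As+\iota\,(E-2b)+(0,\sigma\xi)\,,\qquad
 \mathsf A=I+r\begin{pmatrix}0&2\\-2&-1\end{pmatrix}+O(r^2)\,,\quad
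 \iota=\begin{pmatrix}r\\(1-r)\bar r\end{pmatrix}.
\end{equation}

The \emph{ideal turn} draws $p\sim\gamma$ and follows the Hamiltonian flow $\ddot{\bar z}=-\bar z-\nabla\psi(\bar z)$ from position $z$ and momentum $p$ for time $\pi$. It preserves $e^{-\psi}\gamma$, and it has
\[
 E^{\rm id}(s,p)=-\int_0^\pi\sin t\;\nabla\psi(\bar z_t)\,\d t\,.
\]
The \emph{quadrature turn} has $E^{\rm qd}(s,p)\deq-\sum_j\omega_j\nabla\psi(\alpha_jz+(1-\alpha_j^2)^{1/2}p)$. Here $(\alpha_j,\omega_j)$ is the rule of Lemma~\ref{lem:quad} with accuracy $r^2$. The following lemma is proved in Appendix~\ref{app:stab}.

\begin{lemma}\label{lem:stab}
Let $\Step(s,p,\xi)$ be the map~\eqref{eq:step} for either of these two turns. Suppose that $s_{k+1}=\Step(s_k,p_k,\xi_k)$ and $\tilde s_{k+1}=\Step(\tilde s_k,p_k,\xi_k)+e_k+m_k$. Then
\[
 |s_n-\tilde s_n|\lesssim e^{-crn}|s_0-\tilde s_0|+\sum_{k<n}e^{-cr(n-k)}|e_k|+\max_{k\le n}\Bigl|\sum_{j<k}m_j\Bigr|\,.
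\]
\end{lemma}

\section{Lower bounds}

\subsection{Main result}

Every cheap algorithm oversamples some event.

\begin{theorem}\label{thm:lower}
There are universal constants $c,C>0$ with the following property. Let $H\ge1$ and $T\ge2$, and consider an algorithm of cost at most $T$. Assume one of the following.
\begin{enumerate}
\item[(a)] Queries return $(f,\nabla f,\nabla^2f)$, and $HT^4\log^7T\le cd$.
\item[(b)] Queries return $(\nabla f,\nabla^2f)$, and $HT^2\le cd$.
\end{enumerate}
Then there are $f\in\F$ and a Borel set $A$ such that
\begin{equation}\label{eq:over}
 \mu_f(A)\ge e^H\pi_f(A)+e^{-CHT^2}\,.
\end{equation}
\end{theorem}

The proof is in Appendix~\ref{app:lower}. Put $T_*(H)\deq(d/H)^{1/4}/\log^{7/4}(2d)$ for oracle (a), and $T_*(H)\deq(d/H)^{1/2}$ for oracle (b).

\begin{corollary}\label{cor:lower}
Consider an algorithm of cost at most $T$, where $T\ge2$. Each guarantee below is assumed to hold for all $f\in\F$.
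\begin{enumerate}
\item If $\Ren_\infty(\mu_f\mmid\pi_f)\le H$ with $H\ge1$, then $T\gtrsim T_*(H)$. In particular, exact samplers have $T\gtrsim T_*(1)$.
\item If $\TV(\mu_f,\pi_f)\le\eps<1$, then $T\gtrsim\min\{T_*(1),\sqrt{\log(1/\eps)}\}$.
\item If $\Ren_q(\mu_f\mmid\pi_f)\le1$, then $T\gtrsim\min\{T_*(1),\sqrt q\}$.
\item If $\log(\d\mu_f/\d\pi_f)$ is $1$-Lipschitz, then $T\gtrsim d^{1/6}/\log^{7/6}(2d)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first two items are immediate. For $q\ge1+2CT^2$, data processing and~\eqref{eq:over} give
\[
 \Ren_q(\mu_f\mmid\pi_f)\ge\frac1{q-1}\log\frac{\mu_f(A)^q}{\pi_f(A)^{q-1}}\ge\frac H2\,.
\]
Taking $H=3$ proves the third item. In the fourth, Herbst's argument gives $\Ren_q\le q/2$ for all $q>1$. So hypothesis (a) must fail for $q=1+2CT^2$ and $H=2q$.
\end{proof}

\subsection{Proof outline of Theorem~\ref{thm:lower}}

Let $\chi$ be a smooth radial cutoff with values in $[0,1]$. It equals $1$ for $|x|\le10\sqrt d$, vanishes for $|x|\ge19\sqrt d$, and satisfies $\|\nabla^l\chi\|\lesssim d^{-l/2}$ for $l\le2$. For a function $G$ on the ball $\mathbb B$ of radius $20\sqrt d$, let
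\[
 f_G(x)\deq|x|^2+\chi(x)\,\bigl(G(x)+G(-x)\bigr)\,.
\]
A query to $f_G$ can be answered with two queries to $G$. We compare $G=g$ with $G=g+\phi$, where $g$ is a random mask and $\phi$ is a smooth step across a random hyperplane.

The step lowers the probability of a cone behind the hyperplane. Under $G=g$, the event that the output falls in this random cone is rare, but conditioning on it leaves the run typical. With high probability such a run has no query near the hyperplane. The following key lemma shows that the step then barely changes the likelihood of the run. We call $(G,\nabla G,\nabla^2G)(x)$ the \emph{jet} of $G$ at $x$.

\begin{lemma}\label{lem:mask}
There is a random $g\in C^2(\mathbb B)$ with the following properties.
\begin{enumerate}
\item With probability at least $1-e^{-d}$, we have $\|\nabla^2f_g-2I\|\le1/2$ everywhere.
\item Consider any algorithm that queries the jet of $G$ at $N\ge2$ points $x_1,\dots,x_N$ and outputs $X$. Its run on $G=g$ can be realized together with an event $\mathcal E$ of probability at least $0.99$ such that the following holds. For every Borel set $U$ and every $\sH>0$ there is a random variable $L\ge0$ such that, for all $\phi\in C^2$ and all Borel sets $A$,
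\begin{multline}\label{eq:change}
 \Pr(\text{the run on }g+\phi\text{ outputs a point of }A)\\
 \ge\E\bigl[L\,\one\{X\in A\}\,\one\{\phi\text{ has jet }(\sH\one_U(x_i),0,0)\text{ at every }x_i\}\bigr]\,.
\end{multline}
Moreover, on $\mathcal E$ we have $\log L\ge-C\sqrt{\log N}\,\sH\Sigma-C\sH^2\Sigma^2$, where
\[
 \Sigma\deq\frac N{\sqrt d}+\sqrt d\sum_{i,j:\ x_i\in U,\ x_j\notin U}\frac{\log^2(2+\sqrt d/|x_i-x_j|)}{|x_i-x_j|^2}\,.
\]
\end{enumerate}
\end{lemma}

It is essential that $\mathcal E$ does not depend on $U$. After conditioning on the cone, the hyperplane is correlated with everything that the algorithm has seen. The proof is in Appendix~\ref{app:mask}.

\section{Matching upper bounds}

\subsection{Main result}

\begin{theorem}\label{thm:upper}
For every $\eps\in(0,1/2]$ there is an algorithm with $\Ren_\infty(\mu_f\mmid\pi_f)\le\eps$ for all $f\in\F$, whose cost is at most
\[
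 d^{1/4}\,\bigl(\log(2d)/\eps\bigr)^{C}\qquad\text{queries to }(f,\nabla f)\,.
\]
The same guarantee can be achieved at a cost of $d^{1/2}(\log(2d)/\eps)^C$ queries to $\nabla f$ alone.
\end{theorem}

The proof is in Appendix~\ref{app:upper}. We work with procedures that are allowed to \emph{fail}. The output law of such a procedure is a sub-probability measure, and the aim is to dominate it by the target. The full algorithm runs the proximal sampler, implements each conditional draw by Algorithm~\ref{alg:main}, and restarts after a failure.

Let $\Lambda\ge C_0\log(2d)$, where $C_0$ is a large universal constant, and set
\begin{equation}\label{eq:param}
 R\deq\Lambda\sqrt d\,,\qquad
 r\deq\begin{cases}\Lambda^{-2}d^{-1/4}&\text{with function values},\\ \Lambda^{-2}d^{-1/2}&\text{without them},\end{cases}
 \qquad n\deq\lceil\Lambda/r\rceil\,,\qquad q\deq\Lambda^2n\,.
\end{equation}

\begin{algorithm}[ht]
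\caption{Dominated sampling from a near-Gaussian law $\nu_F$}\label{alg:main}
\begin{algorithmic}[1]
\Require $F$ and $h$ as in~\eqref{eq:near}.
\State If $h\le1/(\Lambda R^2)$: draw $Z\sim\gamma$, fail if $|Z|>R$, and otherwise return $Z$.
\State Draw $Y$ approximately from $\nu_F*\gamma$ by Lemma~\ref{lem:prep}. Fail if $|Y|>R$.
\State Write the density proportional to $\nu_F(x)\exp(-|x-Y|^2/2)$ in the form~\eqref{eq:near}, with $h/2$ in place of $h$. Draw $x_0$ from it by a recursive call.
\State Apply the filter of Section~\ref{sec:filter} to $x_0$, and return the result.
\end{algorithmic}
\end{algorithm}

\subsection{Proof outline of Theorem~\ref{thm:upper}}

\subsubsection{A R\'enyi guarantee of high order}

The first ingredient is the reflected chain with quadrature turns. Its cost is linear in the R\'enyi order. The proof is in Appendix~\ref{app:prep}.

\begin{lemma}\label{lem:prep}
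With $q\Lambda^C$ gradient queries, one can generate $Y$ whose density $G$ with respect to $\nu_F*\gamma$ satisfies $\|G\|_{L^q(\nu_F*\gamma)}\le e^{C/\Lambda}$.
\end{lemma}

\subsubsection{Key lemma: the filter}\label{sec:filter}

The filter converts this $L^q$ bound into an $L^\infty$ bound. It uses a third kind of turn.

The \emph{jump turn} draws $p_0\sim\gamma$ and follows $\dot z=p$, $\dot p=-z$ for time $\pi$, with jumps in $p$. Let $\sn\deq\nabla\psi(z)/|\nabla\psi(z)|$, or a fixed unit vector if $\nabla\psi(z)=0$. Let $u\deq\langle p,\sn\rangle$ and $\varphi(t)\deq\psi(z_t)$, so that $\varphi'=|\nabla\psi|\,u$. Jumps change only the component $u$, and there are two kinds.
\begin{itemize}
\item At rate $1$, a \emph{refresh} replaces $u$ by an independent $\N(0,1)$ variable.
\item At rate $\min\{1,(\varphi')_+\}$, a \emph{bounce} replaces $u$ by $-u$.
\end{itemize}
By Poisson thinning, a jump turn is simulated exactly with $O(1)$ expected gradient queries. Its \emph{defect} is
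\[
 m\deq\sum_{\text{jump times }t}\sin t\;\Delta p_t+\int_0^\pi\sin t\;\nabla\psi(z_t)\,\d t\,.
\]
Let $\widehat m$ be the unbiased estimate of $m$ that replaces the integral by $\pi$ times the integrand at an independent uniform time.

Given $x_0$, the \emph{filter} draws $v_0\sim\gamma$ and performs $n$ steps with jump turns. It returns $x_n$ if the following three checks succeed, and fails otherwise.
\begin{enumerate}
\item \textbf{Regularity.} In each turn there are at most $1/r$ jumps, $\sum_t|\Delta p_t|\le1/r$, and $|y|^2+|z_t|^2+|p_t|^2\le R^2$ at all times.
\item \textbf{Energy test.} For each turn, draw ten uniform times in $[0,\pi]$. Consider every dyadic subinterval $[t,t']$ of $[0,\pi]$ that contains one of them and has generation at most $\lceil20\log_2(\Lambda d)\rceil$. Check that $|\varphi(t')-\varphi(t)|\le(t'-t)/2$.
\item \textbf{Drift test.} Check that $\max_{k\le n}|\sum_{j<k}\widehat m_j|\le\sqrt{\Lambda n}$.
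\end{enumerate}
Only the energy test uses function values. By~\eqref{eq:psi}, a regular turn has $|\varphi'|\le2r^2R^2$. With the second choice of $r$ in~\eqref{eq:param} this is below $1/2$, so the test always passes and is omitted.

\begin{lemma}\label{lem:filter}
The filter makes at most $n\Lambda^C$ queries in expectation, and it has the following properties.
\begin{enumerate}
\item If $x_0\sim\nu_F$, then it fails with probability at most $C/\Lambda$.
\item Let $G\ge0$. If the law of $x_0$ is at most $(G*\gamma)\,\nu_F$, then the output law is at most $e^{C/\Lambda}\|G\|_{L^q(\nu_F*\gamma)}\,\nu_F$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:filter}, and the idea is as follows. Capping the bounce rate violates detailed balance by an explicit weight. The energy test passes with probability essentially at most this weight. The output density at $x$ is therefore bounded by an average of $G*\gamma$ over runs started at $x$. For every $x$, the drift test forces such a run to end within about $\sqrt{\Lambda n}$ of an exact sample. Since $\Lambda n\ll q$, H\"older's inequality absorbs this displacement.

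\section{Conclusion}

Polynomial dimension dependence is intrinsic to well-conditioned log-concave sampling once the density ratio has to be bounded. The exponent is $1/4$ with function values and $1/2$ without them. We leave open whether exact samplers can attain these exponents, and how the complexity depends on the condition number. For finite R\'enyi orders, it would be interesting to close the gap between the factor $\sqrt q$ in Corollary~\ref{cor:lower} and the factor $q$ in Lemma~\ref{lem:prep}.

\appendix

\section{Notation and standard facts}\label{app:notation}

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm. The constants $c,C>0$, and those implicit in $\lesssim$ and $O(\cdot)$, are universal. The R\'enyi divergence of order $q>1$ is $\Ren_q(\mu\mmid\pi)=\frac1{q-1}\log\int(\d\mu/\d\pi)^q\,\d\pi$. Since $C_0$ is large, $e^{-c\Lambda}$ is smaller than each fixed negative power of $\Lambda d$ that occurs below.

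We use the following standard facts.
\begin{itemize}
\item An $\alpha$-strongly log-concave law satisfies the Poincar\'e, log-Sobolev and Talagrand inequalities with constant $1/\alpha$. A $1$-Lipschitz function deviates from its mean by $O(\sqrt{l/\alpha})$ in $L^l$~\cite{BGL14}.
\item A martingale in $\R^d$ that starts at $0$ and has increments of norm at most $1$ satisfies $\Pr(\max_{k\le n}|M_k|\ge t)\le2e^{-t^2/(2n)}$~\cite{Pin94}.
\item Suppose that a centered Gaussian process has variances at most $1$, and covering numbers at most $(K/\delta)^{D}$ at each scale $\delta\le1$, where $K\ge2$ and $D\ge1$. By the Dudley and Borell--TIS inequalities, the supremum of its absolute value exceeds $C\sqrt{D\log K}+t$ with probability at most $2e^{-t^2/2}$~\cite{AT07}.
\end{itemize}

\section{Helper results}

\subsection{Quadrature and Gaussian coupling}

\begin{lemma}\label{lem:quad}
For $\delta\in(0,1/2)$ there are $O(\log^2(1/\delta))$ nodes $\alpha_j\in[-1,1]$ and weights $\omega_j\ge0$ with $\sum_j\omega_j=2$, such that $|\sum_j\omega_j\alpha_j^k-\int_{-1}^1\alpha^k\,\d\alpha|\le\delta$ for every integer $k\ge0$.
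\end{lemma}

\begin{proof}
Use the intervals $\pm[1-2^{-i},1-2^{-i-1}]$ for $0\le i\le\log_2(8/\delta)$. The disc with the same center as such an interval and three times its radius lies in the closed unit disc. Hence, on that interval, $\alpha^k$ is within $O(3^{-l})$ of its Taylor polynomial of degree $l$, uniformly in $k$. Apply Gaussian quadrature with $O(\log(1/\delta))$ nodes on each interval. Use one node on each of the two remaining end intervals.
\end{proof}

\begin{lemma}\label{lem:couple}
Let $\Psi,\bar\Psi:\R^d\to\R^d$ be $\lambda$-Lipschitz with mean zero under $\gamma$, and let $\sigma\ge\lambda$. There is a coupling of $(p,\xi)\sim\gamma\otimes\gamma$ and $(\bar p,\bar\xi)\sim\gamma\otimes\gamma$ such that, for all $l\ge2$,
\[
 \|\Psi(p)+\sigma\xi-\bar\Psi(\bar p)-\sigma\bar\xi\|_{L^l}\lesssim\frac{\lambda^2}\sigma\,(\sqrt d+\sqrt l)\,.
\]
\end{lemma}

\begin{proof}
Let $p=B_1$ and $\xi=B_1'$ for independent Brownian motions $B,B'$. The Clark--Ocone formula gives $\Psi(p)=\int_0^1J_t\,\d B_t$ with $\|J_t\|\le\lambda$. By L\'evy's characterization,
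\[
 \Gamma\deq\Psi(p)+\int_0^1(\sigma^2I-J_tJ_t^\top)^{1/2}\,\d B'_t\sim\N(0,\sigma^2I)\,.
\]
Given $B$, the vector $\Psi(p)+\sigma\xi-\Gamma$ is a centered Gaussian with covariance at most $(\lambda^2/\sigma)^2I$. Do the same for $\bar\Psi$, and glue the two constructions along $\Gamma$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:stab}}\label{app:stab}

The vector $\nabla\psi(z)=r[\nabla F(\bar ry+r(z-b))-\nabla F(\bar ry)]$ is $3hr$-Lipschitz in $y$ and $hr^2$-Lipschitz in $z$. Thus $E^{\rm qd}$ is $O(hr)$-Lipschitz in $s$ and $O(hr^2)$-Lipschitz in $p$. By Gr\"onwall's inequality, the same holds for $E^{\rm id}$.

The $2\times2$ matrix displayed in~\eqref{eq:step} has eigenvalues with real part $-1/2$. So there is a fixed norm, equivalent to the Euclidean norm up to universal constants, in which $\mathsf A$ is a $(1-2cr)$-contraction. For small $h_0$, the map $\Step(\cdot,p,\xi)$ is then a $(1-cr)$-contraction. Also, $s\mapsto\Step(s,p,\xi)-s$ is $O(r)$-Lipschitz. With $M_k\deq\sum_{j<k}m_j$, this gives
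\[
 \tilde s_{k+1}-M_{k+1}=\Step(\tilde s_k-M_k,p_k,\xi_k)+e_k+O(r|M_k|)\,.
\]
Subtract the recursion for $s_k$ and iterate. \qed

\section{Proofs for the lower bounds}

\subsection{Proof of Lemma~\ref{lem:mask}}\label{app:mask}

\paragraph{The mask.}
Let $B:\R^5\to[0,1]$ be the tensor product of cardinal B-splines of degree five. It is $C^4$, its support is $[0,6]^5$, and its integer translates sum to $1$. For $j\ge0$ and $z\in\Z^5$, put $\rho_j\deq2^{-j}\sqrt d$ and $B_{j,z}(y)\deq B(y/\rho_j-z)$. The refinement equation for B-splines states that
\begin{equation}\label{eq:refine}
 B_{j-1,z'}=\sum_z\beta_{z-2z'}B_{j,z}\,,\qquad\beta\ge0\,,\qquad\sum_{z'}\beta_{z-2z'}=1\,,
\end{equation}
for a finitely supported sequence $\beta$. Call $z'$ a \emph{parent} of $z$ if $\beta_{z-2z'}>0$. In that case $\supp B_{j,z}\subseteq\supp B_{j-1,z'}$.

Let $\Omega$ be the set of triples $(\Theta,j,z)$ with $\Theta\in\R^{5\times d}$. Equip it with the standard Gaussian measure in $\Theta$ and the counting measure in $(j,z)$. Let $\sW$ be white noise on $\Omega$. For a small universal constant $\eta>0$, define $\Phi(x)\in L^2(\Omega)$ and the mask by
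\[
 \Phi(x)(\Theta,j,z)\deq a_jB_{j,z}(\Theta x)\,,\qquad a_j\deq\frac{\eta\,\rho_j^2}{(j+1)^2\sqrt d}\,,\qquad g(x)\deq\sW(\Phi(x))\,.
\]

Let $g_j$ be the contribution of level $j$. At each level only $O(1)$ supports contain a given point, and $\Theta e\sim\N(0,I_5)$ for every unit vector $e$. So every derivative of $g_j$ of order $l\le4$ in unit directions has standard deviation $O(a_j\rho_j^{-l})$. In particular, $g_j$ has a $C^2$ version.

For $l\le2$, consider the process $(x,e)\mapsto\partial_e^lg_j(x)/(Ca_j\rho_j^{-l})$ on $\mathbb B\times S^{d-1}$. Its covering numbers are at most $(C2^j/\delta)^{2d}$. Hence, outside an event of probability $e^{-2d(j+1)}$,
\[
 \sup_{\mathbb B}\|\nabla^lg_j\|\lesssim a_j\rho_j^{-l}\sqrt{d(j+1)}=\eta\,\rho_j^{2-l}(j+1)^{-3/2}\,,\qquad l=0,1,2\,.
\]
Therefore $\sum_jg_j$ converges in $C^2(\mathbb B)$ almost surely. With probability at least $1-e^{-d}$ we have $\|\nabla^lg\|\lesssim\eta d^{1-l/2}$ for $l\le2$. Fixing $\eta$ small proves the first claim. The same estimates show that $x\mapsto\sW(\Phi(x)\one_S)$ has a $C^2$ version for every measurable $S\subseteq\Omega$.

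\paragraph{Revealing the noise one query at a time.}
Condition on the internal randomness of the algorithm. Say that $x$ \emph{touches} $(\Theta,j,z)$ if $\Theta x\in\supp B_{j,z}$. Let $S_i$ be the set of triples touched by $x_i$ and by no earlier query, and let $S_{N+1}$ be the rest of $\Omega$.

Take independent white noises $\sW_1,\dots,\sW_{N+1}$. Once $x_i$ has been chosen, set $g^{(i)}\deq\sW_i(\Phi(\cdot)\one_{S_i})$, and answer the query with the jet of $g^{(1)}+\dots+g^{(i)}$. Finally, define $g^{(N+1)}$ in the same way and put $g\deq\sum_ig^{(i)}$.

This field has the law of the mask. Indeed, a linear combination of its values is a sum of conditionally centered Gaussian terms whose conditional variances add up to a deterministic number, because the $S_i$ partition $\Omega$. Also, for $i'>i$ the jet of $g^{(i')}$ at $x_i$ vanishes almost surely. So we have constructed the run on $g$.

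\paragraph{An interpolant built online.}
Let $\sigma_i\deq\one_U(x_i)$. For a touched triple, let $\tau(j,z)$ be the index of the first query that touches it; we suppress $\Theta$ from the notation. The parents of $(j,z)$ are touched no later than $(j,z)$. Define $\theta$ to be zero on untouched triples. On touched triples, set
\[
 \theta(\Theta,j,z)\deq\frac{\sH}{a_j}\Bigl(\sigma_{\tau(j,z)}-\one_{j\ge1}\sum_{z'}\beta_{z-2z'}\,\sigma_{\tau(j-1,z')}\Bigr)\,.
\]
Then $\theta\one_{S_i}$ depends only on $x_1,\dots,x_i$. By~\eqref{eq:refine},
\begin{equation}\label{eq:decomp}
 \theta=\sH\sum_i\sigma_ie_i+\sH\sum_{i'<i}(\sigma_i-\sigma_{i'})\,e_{ii'}\,,
\end{equation}
where
\[
 e_i\deq\frac{\one_{S_i}\one_{j=0}}{a_0}\,,\qquad
 e_{ii'}\deq\frac{\one_{S_i}\one_{j\ge1}}{a_j}\sum_{z':\ \tau(j-1,z')=i'}\beta_{z-2z'}\,.
\]
These functions depend on $x_1,\dots,x_i$, but not on $U$ or $\sH$.

We have $\|e_i\|_{L^2}\lesssim d^{-1/2}$. Let $\Delta\deq|x_i-x_{i'}|$. If $\Delta=0$, then $S_i$ is empty. Otherwise, $e_{ii'}$ can be nonzero at level $j$ only if $|\Theta(x_i-x_{i'})|\le C\rho_j$. Therefore
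\begin{equation}\label{eq:norm}
 \|e_{ii'}\|_{L^2}^2\lesssim\sum_{j\ge1}\frac{d\,(j+1)^4}{\rho_j^4}\min\Bigl\{1,\frac{\rho_j^5}{\Delta^5}\Bigr\}\lesssim\frac{d\log^4(2+\sqrt d/\Delta)}{\Delta^4}\,.
\end{equation}
In particular, $\theta\in L^2(\Omega)$.

We claim that the $C^2$ function $I(x)\deq\langle\theta,\Phi(x)\rangle_{L^2}$ has jet $(\sH\sigma_i,0,0)$ at each $x_i$. Fix a matrix $\Theta$ that is injective on the set of queries, as almost every $\Theta$ is. For each $J$, all splines of level at most $J$ that do not vanish in a small neighborhood of $\Theta x_i$ are touched by $x_i$. In that neighborhood,~\eqref{eq:refine} makes the following sum telescope:
\[
 \sum_{j\le J}\sum_za_j\theta(\Theta,j,z)B_{j,z}=\sH\sum_z\sigma_{\tau(J,z)}B_{J,z}\,.
\]
Take $J$ so large that projected queries with different labels are more than $C\rho_J$ apart. Then the right-hand side equals $\sH\sigma_i$ near $\Theta x_i$, and $\theta(\Theta,j,\cdot)=0$ for $j>J$. Differentiating and integrating over $\Theta$ proves the claim.

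\paragraph{Change of measure.}
Let
\[
 L\deq\exp\Bigl(\sum_{i\le N}\sW_i(\theta\one_{S_i})-\tfrac12\|\theta\|_{L^2}^2\Bigr)\,.
\]
Apply the Cameron--Martin theorem successively for $i=1,\dots,N$. It shows that $L\,\d\Pr$ is a probability measure under which each $\sW_i-\theta\one_{S_i}$ is white noise given the past. By the argument used above for $g$, the field $g-I$ has the law of the mask under this measure. If $\phi$ and $I$ have the same jets at all $x_i$, then the run on $(g-I)+\phi$ coincides with the run on $g$. This proves~\eqref{eq:change}.

Each of $\sW_i(e_i)$ and $\sW_i(e_{ii'})$ is a centered Gaussian given the past. Let $\mathcal E$ be the event that each of them is at most $C\sqrt{\log N}$ conditional standard deviations in absolute value. A union bound gives $\Pr(\mathcal E)\ge0.99$. The lower bound on $\log L$ now follows from~\eqref{eq:decomp},~\eqref{eq:norm} and the triangle inequality. \qed

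\subsection{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

In case (a), let $g$ be the mask, and call it \emph{good} if the first conclusion of Lemma~\ref{lem:mask} holds. In case (b), let $g=0$, which is good. Set
\[
 \sH\deq20H\,,\qquad N\deq2\lceil10T\rceil\,,\qquad w\deq C_1\sqrt{\sH}\,,\qquad k\deq C_2\sH N^2\,.
\]
We choose $C_1$ large, then $C_2$ large, and then the constant $c$ in the theorem small. In particular, $k/d$ is as small as we wish.

\paragraph{The hard instances.}
Let $\mathcal S\deq\{\sqrt d/10\le|x|\le10\sqrt d\}$. For $f\in\F$ we have $\pi_f\le3^{d/2}\gamma$, so Gaussian tail bounds give $\pi_f(\mathcal S^{\mathsf c})\le2e^{-d}$. If $\mu_f(\mathcal S^{\mathsf c})\ge1/10$ for some $f\in\F$, then $A=\mathcal S^{\mathsf c}$ satisfies~\eqref{eq:over}. From now on assume that there is no such $f$.

Fix a smooth $\zeta:\R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Independently of $g$ and of each other, draw $u$ uniformly from $S^{d-1}$ and $s$ uniformly from $[\sqrt k/40,\sqrt k/20]$. Let
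\[
 \phi(x)\deq\sH\,\zeta\Bigl(\frac{\langle u,x\rangle-s}w\Bigr)\,,\qquad
 A_u\deq\bigl\{x\in\mathcal S:\ \langle u,x\rangle\ge\sqrt{k/d}\,|x|\bigr\}\,.
\]
The step changes the Hessian by $O(\sH/w^2+\sH/(w\sqrt d)+\sH/d)$, which is at most $1/2$. Since $f_g$ and $f_{g+\phi}$ are even, both belong to $\F$ when $g$ is good.

Every $x\in\mathcal S$ lies in $A_u$ with the same probability $\omega=\Pr(u_1\ge\sqrt{k/d})$. The density of $u_1$ is comparable to $\sqrt d\,(1-t^2)^{(d-3)/2}$, so $\omega\ge e^{-Ck}$.

\paragraph{The target mass of the cone.}
Let $g$ be good. The difference $f_{g+\phi}-f_g$ equals $\sH$ on $A_u$, and it vanishes where $|\langle u,x\rangle|\le s$. The latter set has $\pi_{f_g}$-mass at least $1-s^{-2}\ge1/2$, by evenness and the Poincar\'e inequality. Thus $\pi_{f_{g+\phi}}(A_u)\le2e^{-\sH}\pi_{f_g}(A_u)$. Averaging over $u$ gives
\begin{equation}\label{eq:target}
 \E\bigl[\pi_{f_{g+\phi}}(A_u)\,\one\{g\text{ good}\}\bigr]\le2e^{-\sH}\omega\,.
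\end{equation}

\paragraph{The output mass of the cone.}
Stop the algorithm without output if it asks for more than $N/2$ queries. After padding with repeated queries, it becomes an algorithm that makes $N$ queries $x_1,\dots,x_N$ to $G$. Run it on $G=g$; this run is independent of $(u,s)$. By Markov's inequality and our assumption on $\mathcal S$, with probability at least $3/4$ it outputs some $X\in\mathcal S$ and, in case (a), the event $\mathcal E$ holds. Fix such a run, and condition $u$ on the event $X\in A_u$.

Without conditioning, $\Pr(|\langle u,e\rangle|>K\sqrt{k/d})\le2e^{-K^2k/2}$ for each unit vector $e$. Recall that $\omega\ge e^{-Ck}$ and $k\ge N^2$. So for a large universal $K$, with conditional probability at least $0.99$,
\begin{equation}\label{eq:proj}
 |\langle u,x_i-x_j\rangle|\le K\sqrt{k/d}\;|x_i-x_j|\qquad\text{for all }i,j\,.
\end{equation}

Put $t_i\deq\langle u,x_i\rangle$ and $\ell\deq\sqrt k/(16000N)$, so that $\ell>w$. Call $s$ \emph{crowded} if some interval $[s-\rho,s+\rho]$ contains more than $\rho/\ell$ of the $t_i$. Any finite family of intervals has a subfamily with the same union that covers no point more than twice. Hence the crowded points have Lebesgue measure at most $4\ell N$, and $s$ is crowded with probability at most $0.01$.

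Suppose that~\eqref{eq:proj} holds and $s$ is not crowded. Then the $m$-th closest $t_i$ is at distance at least $m\ell$ from $s$. In particular, $\phi$ has jet $(\sH\one_U(x_i),0,0)$ at each $x_i$, where $U\deq\{\langle u,\cdot\rangle>s\}$. In case (b), the runs on $g$ and on $g+\phi$ are therefore identical.

In case (a), consider two queries on opposite sides of $\partial U$, with ranks $m$ and $m'$. By~\eqref{eq:proj}, their distance is $\gtrsim(m+m')\sqrt d/N$. Hence
\[
 \Sigma\lesssim\frac N{\sqrt d}+\frac{N^2\log^2N}{\sqrt d}\sum_{m,m'\le N}\frac1{(m+m')^2}\lesssim\frac{N^2\log^3N}{\sqrt d}\,.
\]
The assumption $HT^4\log^7T\le cd$ then gives $\log L\ge-\sH/2$.

In both cases, the stopped algorithm run on $g+\phi$ outputs a point of $A_u$ with probability at least $\frac12e^{-\sH/2}\omega$. Together with~\eqref{eq:target}, this yields
\[
 \E\bigl[\bigl(\mu_{f_{g+\phi}}(A_u)-e^H\pi_{f_{g+\phi}}(A_u)\bigr)\one\{g\text{ good}\}\bigr]
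 \ge\bigl(\tfrac12e^{-10H}-2e^{-19H}\bigr)\omega-e^{-d}\ge e^{-CHT^2}\,.
\]
So some realization with $g$ good satisfies~\eqref{eq:over}. \qed

\section{Proofs for the upper bounds}

\subsection{Proof of Lemma~\ref{lem:prep}}\label{app:prep}

In this subsection only, the chain uses $r\deq1/(q\Lambda^3)$ and $n\deq\lceil\Lambda/r\rceil$. Run $n$ steps with quadrature turns from $s_0=0$. Output $Y=x_n+Z$, where $Z\sim\gamma$ is independent. We compare this chain with the ideal chain $(\bar s_k)$ started from $\Pi$. Throughout, $l\ge2$.

\paragraph{Bias.}
By~\eqref{eq:psi} and Gr\"onwall's inequality, replacing $\bar z_t$ by $z\cos t+p\sin t$ changes $E^{\rm id}$ by $O(r^4(|z|+|p|+|b|))$. After this replacement, the mean over $p$ is $-\int_{-1}^1P_\alpha\nabla\psi(z)\,\d\alpha$, where
\[
 P_\alpha V(z)\deq\E\,V\bigl(\alpha z+\sqrt{1-\alpha^2}\,p\bigr)\,.
\]
The operator $P_\alpha$ multiplies Hermite polynomials of degree $k$ by $\alpha^k$. Let
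\[
 \delta(z)\deq\Bigl|\sum_j\omega_jP_{\alpha_j}\nabla\psi(z)-\int_{-1}^1P_\alpha\nabla\psi(z)\,\d\alpha\Bigr|\,.
\]
Lemma~\ref{lem:quad} gives $\|\delta\|_{L^2(\gamma)}\le r^2\|\nabla\psi\|_{L^2(\gamma)}\le r^4(\sqrt d+|b|)$. The function $\delta$ is also $4r^2$-Lipschitz.

Under $\Pi$, the law of $z$ given $y$ is $\frac12$-strongly log-concave. By the Talagrand and log-Sobolev inequalities, it is within $W_2$ distance $2\|\nabla\psi\|_{L^2(\gamma)}$ of $\gamma$. Lipschitz concentration now gives
\[
 \|\E_pE^{\rm id}-\E_pE^{\rm qd}\|_{L^l(\Pi)}\lesssim r^4\sqrt d+r^2\sqrt l\,.
\]

\paragraph{Fluctuations.}
At step $k$, let $\Psi$ and $\bar\Psi$ be the centered versions of $E^{\rm qd}(\bar s_k,\cdot)$ and $E^{\rm id}(\bar s_k,\cdot)$. They are $O(r^2)$-Lipschitz, and $\sigma\ge\sqrt r$. Given the past, couple the inputs $(p_k,\xi_k)$ and $(\bar p_k,\bar\xi_k)$ of the two chains by Lemma~\ref{lem:couple}, applied to $(1-r)\bar r\Psi$ and $(1-r)\bar r\bar\Psi$. By~\eqref{eq:step},
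\[
 \bar s_{k+1}=\Step^{\rm qd}(\bar s_k,p_k,\xi_k)+e_k+m_k\,,\qquad m_k\deq\bigl(r\bar\Psi(\bar p_k)-r\Psi(p_k),\,0\bigr)\,.
\]
Here $e_k$ consists of the bias and the coupling error, so $\|e_k\|_{L^l}\lesssim r^{7/2}\sqrt d+r^2\sqrt l$.

Given the past, $m_k$ is a centered sub-Gaussian vector with parameter $O(r^3)$. Thus $\sum_{k<n}m_k$ is sub-Gaussian with parameter $O(r^3\sqrt n)$. By Doob's inequality, the largest partial sum has $L^l$ norm $O(r^3\sqrt n(\sqrt d+\sqrt l))$. Lemma~\ref{lem:stab} yields
\[
 \|x_n-\bar x_n\|_{L^l}\lesssim\Lambda r^{5/2}\sqrt d+\Lambda r\sqrt l\,.
\]

\paragraph{Conclusion.}
By Markov's inequality, $|x_n-\bar x_n|\le C\Lambda(r^{5/2}\sqrt d+r\sqrt l)$ with probability at least $1-e^{-l}$. Also, $q\Lambda r=\Lambda^{-2}$ is small. Joint convexity and the formula for the R\'enyi divergence between Gaussians therefore give
\[
 \|G\|_{L^q(\nu_F*\gamma)}^q\le\E\exp\bigl(q^2|x_n-\bar x_n|^2/2\bigr)\le2\exp(Cq^2\Lambda^2r^5d)\,.
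\]
Finally, $r^4d\le1$, $q\Lambda^2r=1/\Lambda$ and $q\ge\Lambda$. Taking $q$-th roots proves the lemma. \qed

\subsection{Time reversal and the energy test}

We return to the parameters~\eqref{eq:param}. Let $\clip$ denote the projection onto $[-1,1]$. Define the \emph{weight} of a jump turn by
\[
 W\deq\exp\Bigl(-\int_0^\pi(\varphi'-\clip\varphi')\,\d t\Bigr)\,.
\]
The \emph{reversal} of a path $(z_t,p_t)$ is the path $(z_{\pi-t},-p_{\pi-t})$.

\begin{lemma}\label{lem:reverse}
Fix $y$, and start a jump turn from $z_0$ with law proportional to $e^{-\psi}\gamma$. Then $\E[W\,\Xi(\text{path})]=\E[\Xi(\text{reversed path})]$ for every measurable $\Xi\ge0$.
\end{lemma}

\begin{proof}
Fix the times and types of the jumps. Let $u_i$ and $u_i'$ be the values of $u$ before and after the $i$-th refresh. The map $(z_0,p_0,(u_i'))\mapsto(z_\pi,p_\pi,(u_i))$ is a composition of rotations and of maps that are orthogonal for fixed $z$. It therefore preserves the standard Gaussian measure.

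With respect to this measure, the density of a path is proportional to the product of three factors: $e^{-\varphi(0)}$, the rates of its bounces, and $\exp(-\int(\clip\varphi')_+)$. For the reversed path, the first factor is $e^{-\varphi(\pi)}$. The second factor is unchanged, because a bounce and a reversal each change the sign of $\varphi'$. The third factor is $\exp(-\int(-\clip\varphi')_+)$. The ratio of the two densities is $W$.
\end{proof}

Consider also the \emph{uncapped} process, whose bounce rate is $(\varphi')_+$. This rate is bounded between refreshes, so the process does not explode. The same proof applies to it with $W=1$, for any duration and any fixed refresh times. Hence it preserves $(e^{-\psi}\gamma)\otimes\gamma$, even conditionally on the refresh times.

\begin{lemma}\label{lem:test}
A regular turn passes the energy test with probability at most $We^{1/(\Lambda n)}$.
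\end{lemma}

\begin{proof}
Call a dyadic interval of an allowed generation \emph{bad} if it violates the tested inequality. If $[0,\pi]$ is bad, then the test always fails. Otherwise, let $\mathcal B$ be the union of the maximal bad intervals. The test passes with probability $(1-|\mathcal B|/\pi)^{10}\le e^{-3|\mathcal B|}$.

The parent of a maximal bad interval $J$ is not bad. If the sibling of $J$ is bad, then it is maximal too, and the mean of $\varphi'$ over the pair is at most $1/2$ in absolute value. If the sibling is not bad, then the mean over $J$ is at most $3/2$ in absolute value. Therefore
\[
 \Bigl|\int_{\mathcal B}(\varphi'-\clip\varphi')\Bigr|\le\tfrac52|\mathcal B|\,.
\]

The rest of $[0,\pi]$ is a union of intervals of the last generation, none of them bad. Each has length at most $\pi(\Lambda d)^{-20}$. Regularity and~\eqref{eq:psi} give $|\varphi'|,|\varphi''|\le R^2$ between jumps. So $|\varphi'|\le1$ on each of these intervals that contains no jump. The remaining intervals contribute at most $Cr^{-1}R^2(\Lambda d)^{-20}\le1/(\Lambda n)$ to the integral. Thus $-\log W\le\frac52|\mathcal B|+1/(\Lambda n)$.
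\end{proof}

\subsection{Proof of Lemma~\ref{lem:filter}}\label{app:filter}

Each turn and its tests use $O(\log(\Lambda d))$ expected queries, which gives the cost.

\paragraph{Failure probability.}
Run the uncapped chain from $\Pi$. At each time within a turn, $(y,z,p)$ has its stationary law. Given $(y,z)$, we have $u\sim\N(0,1)$. By~\eqref{eq:psi}, $|\nabla\psi|\le r^2|w|$, which is at most $\Lambda^{-3}$ when $|w|\le R$. Gaussian tail bounds give
\[
 \E\,(|\varphi'|-\tfrac14)_+\lesssim e^{-\Lambda}\,.
\]
Consequently, the capped and uncapped chains can be coupled to agree outside an event of probability $O(ne^{-\Lambda})$. It suffices to examine the three checks on the uncapped chain.

By Jensen's and Markov's inequalities, each tested interval is bad with probability $O(e^{-\Lambda})$. The quantity $|y|^2+|z|^2+|p|^2$ changes within a turn only at refreshes. So it exceeds $R^2$ in a given turn with probability $O(e^{-\Lambda})$.

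The jump rates and jump sizes have bounded moments of each fixed order at stationarity. By compensating the jumps, we see that their number and their total size in one turn have bounded second moments. Each exceeds $1/r$ with probability $O(r^2)$. Since $nr^2\lesssim1/\Lambda$, the first two checks fail with probability $O(1/\Lambda)$.

For the drift test, concatenate the turns in time. After compensating the jumps, the partial sums of the defects equal a martingale with second moment $O(n)$, plus $\int\sin t\;V\,\d t$, where
\[
 V\deq\bigl(|\nabla\psi|\,(1-2u_+^2)-u\bigr)\,\sn\,.
\]
The mean of $V$ over $u\sim\N(0,1)$ is zero, and $\E|V|^2\lesssim1$.

Refreshes occur at rate $1$. So, up to another martingale with second moment $O(n)$, this integral equals the sum of $\sin t\;V_{t-}$ over the refresh times. Condition on these times. By stationarity, the value $u_{t-}$ discarded at a refresh is a standard Gaussian, independent of the other coordinates and hence of the whole future. The terms $\sin t\;V_{t-}$ are therefore martingale differences in reversed time.

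The errors $\widehat m_j-m_j$ are also martingale differences with bounded second moments. Doob's inequality, applied in both time directions, gives $\E\max_k|\sum_{j<k}\widehat m_j|^2\lesssim n$. Hence the drift test fails with probability $O(1/\Lambda)$.

\paragraph{Domination.}
Let $S\deq\max_{k\le n}|\sum_{j<k}m_j|$. On a regular path $|\nabla\psi|\le2\Lambda^{-3}$, so $|\widehat m_j-m_j|\le1$. Given such a path, the drift test passes with probability at most
\[
 \beta(S)\deq\min\Bigl\{1,\ 2\exp\Bigl(-\frac{(S-\sqrt{\Lambda n})_+^2}{2n}\Bigr)\Bigr\}\,.
\]
The tests use independent randomness. By Lemma~\ref{lem:test}, a regular path is accepted with probability at most $e^{1/\Lambda}\beta(S)\prod_kW_k$.

The run alternates turns with the update $v\mapsto-(1-r)v+\sigma\xi$, which is reversible for $\Pi$. The last such update does not affect $x_n$, and without it the sequence of operations is a palindrome. By Lemma~\ref{lem:reverse}, weighting the run from $\Pi$ by $\prod_kW_k$ gives the law of the reversed run. Reversal preserves regularity and each defect, so it changes $S$ by at most a factor of $2$. Thus the output density with respect to $\nu_F$ is, at almost every $x$, at most
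\begin{equation}\label{eq:back}
 e^{1/\Lambda}\,\E_x\bigl[(G*\gamma)(x_n)\,\one\{\text{regular}\}\,\beta(S/2)\bigr]\,.
\end{equation}
Here $\E_x$ refers to the capped chain started at $x_0=x$. Regularity forces $|x|\le2R$.

In a jump turn, $E=-\int_0^\pi\sin t\;\nabla\psi(z_t)\,\d t+m$. If the turn is regular, then $z_t$ and the ideal trajectory with the same initial data both stay within $O(1/r)$ of $z_0\cos t+p_0\sin t$. By~\eqref{eq:psi},
\[
 E=E^{\rm id}(s,p_0)+m+O(r)\,.
\]
Run the ideal chain from an independent $\bar x_0\sim\nu_F$, with the same $v_0$, the same initial momenta and the same noises $\xi_k$. Then $\bar x_n\sim\nu_F$. On regular paths, Lemma~\ref{lem:stab} gives
\[
 |x_n-\bar x_n|\lesssim1+S+e^{-c\Lambda}|x-\bar x_0|\,.
\]
A Gaussian change of measure and H\"older's inequality give
\[
 (G*\gamma)(x_n)\le\bigl((G^q*\gamma)(\bar x_n)\bigr)^{1/q}\exp\Bigl(\frac{|x_n-\bar x_n|^2}{2(q-1)}\Bigr)\,.
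\]

We claim that $\beta(S/2)\exp(C(1+S^2)/q)\le e^{C'/\Lambda}$ for all $S$. For $S\le4\sqrt{\Lambda n}$, this follows from $q=\Lambda^2n$. For larger $S$, it follows from $\beta(S/2)\le2e^{-S^2/(32n)}$.

Substitute these bounds into~\eqref{eq:back}, and apply H\"older's inequality once more. We have $\E(G^q*\gamma)(\bar x_n)=\|G\|^q_{L^q(\nu_F*\gamma)}$. The remaining factor $\exp(Ce^{-2c\Lambda}|x-\bar x_0|^2)$ has $L^2$ norm at most $1+1/\Lambda$, by the Gaussian tails of $\nu_F$. This proves the second claim. \qed

\subsection{Proof of Theorem~\ref{thm:upper}}\label{app:upper}

Take $\Lambda\deq(C_0\log(2d)/\eps)^3$, so that $\log^2(\Lambda d)/\Lambda$ is a small multiple of $\eps$.

\paragraph{Centering.}
Suppose that $\|\nabla^2F\|\le h\le h_0$. Translating by a vector $a$ replaces $F$ by $F(a+\cdot)+\langle a,\cdot\rangle$. The gradient of the new function at $0$ is $a+\nabla F(a)$. The iteration $a\gets-\nabla F(a)$ is an $h$-contraction, so it achieves~\eqref{eq:near} after $O(\log(2+|\nabla F(0)|/h))$ queries. This change of variables is exact. In each use below it costs $O(\log(\Lambda d))$ queries.

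\paragraph{Analysis of Algorithm~\ref{alg:main}.}
In line 3, the substitution $x=Y/2+x'/\sqrt2$ gives the perturbation $F(Y/2+x'/\sqrt2)$, whose Hessian is bounded by $h/2$. So the recursion has $O(\log(\Lambda d))$ levels. We show by induction that, $j$ levels above the base case, the output law is at most $e^{C(j+1)/\Lambda}\nu_F$ and the failure probability is $O((j+1)/\Lambda)$.

In the base case, normalize $F(0)=0$, so that $|F(x)|\le h(|x|+|x|^2/2)$. For $|x|\le R$,
\[
 \frac{\d\gamma}{\d\nu_F}(x)=e^{F(x)}\,\E_\gamma e^{-F}\le e^{ChR^2}\le e^{C/\Lambda}\,.
\]
The failure probability is at most $e^{-\Lambda}$.

For the inductive step, an exact draw in line 3 would give $x_0$ the law $(G*\gamma)\,\nu_F$, by Bayes' rule. The actual law is therefore at most $e^{Cj/\Lambda}(G*\gamma)\,\nu_F$. Lemmas~\ref{lem:prep} and~\ref{lem:filter} give the required domination. By H\"older's inequality and the first part of Lemma~\ref{lem:filter}, the filter fails with probability $\lesssim(C/\Lambda)^{1-1/q}\lesssim1/\Lambda$. The event $|Y|>R$ is bounded in the same way. This completes the induction. The total cost of Algorithm~\ref{alg:main} is at most $q\Lambda^C$.

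\paragraph{The outer chain.}
Let $P$ be the kernel of the ideal proximal sampler for $\pi\deq\pi_f$, with $\tau=h_0/3$. Start it from $\mu_0\deq\N(0,I/3)$, and let $g_0\deq\d\mu_0/\d\pi\le3^{d/2}$. By reversibility, the density with respect to $\pi$ after $K$ steps is $P^Kg_0$.

The conditional potentials at two centers $y,y'$ are $(1+1/\tau)$-strongly convex, and their gradients differ by $|y-y'|/\tau$. Synchronous coupling of their Langevin diffusions gives conditional draws at distance at most $|y-y'|/(1+\tau)$ almost surely. Hence two copies of the chain can be coupled to contract by the factor $1/(1+\tau)$ at each step.

Start one copy $(X_k)$ at a point $x$ with $|x|\le R$. Start the other, $(\bar X_k)$, from $\pi$ conditioned on the ball of radius $R$; this law is at most $(1+e^{-\Lambda})\pi$. The function $\log g_0$ is concave and satisfies $|\nabla\log g_0(x')|\le2|x'|$. Therefore, for $K\deq\lceil C\log(\Lambda d)\rceil$,
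\begin{align*}
 P^Kg_0(x)&\le\E\bigl[g_0(\bar X_K)\,e^{2|\bar X_K|\,|X_K-\bar X_K|}\bigr]\\
 &\le(1+e^{-\Lambda})\,\E_{X\sim\mu_0}\exp\bigl(4R\,(1+\tau)^{-K}|X|\bigr)\le e^{1/\Lambda}\,.
\end{align*}

Now run $K$ steps, using Algorithm~\ref{alg:main} for each conditional draw. Declare failure if a call fails, or if a center or the final point has norm greater than $R$. Each implemented kernel is at most $e^{C\log(\Lambda d)/\Lambda}$ times the ideal one. So the output law is at most $e^{\eps/2}\pi$.

Along the ideal chain, each of the norm conditions fails with probability at most $3^{d/2}e^{-cR^2}\le e^{-\Lambda}$. The total failure probability is thus $O(\log^2(\Lambda d)/\Lambda)\le\eps/4$. Repeat the whole run until it succeeds. This at most doubles the expected cost, and it gives
\[
 \mu_f\le\frac{e^{\eps/2}}{1-\eps/4}\,\pi_f\le e^\eps\,\pi_f\,.
\]
The expected number of queries is at most $q\Lambda^C$. By~\eqref{eq:param}, this is $d^{1/4}\Lambda^{O(1)}$ with function values and $d^{1/2}\Lambda^{O(1)}$ without them. \qed

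\end{document}
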